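\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\var}{Var}

\begin{document}

\title{{\bf Exponential tails and variance for the cover time of
two-dimensional supercritical percolation clusters}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the cover time of the largest cluster of bond percolation on the
$n\times n$ torus. For every $p>1/2$ we show that it is concentrated around its
mean on the scale $n^2\log n$, with exponential bounds on both tails, and that
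this scale is optimal. In particular, its variance is of order
$n^4(\log n)^2$. The previous bound on the fluctuations, which follows from a
theorem of Zhai (2018), was $n^2(\log n)^{3/2}$. Thus the tightness conjecture
of Bramson and Zeitouni (2009), recently proved for $p=1$, holds throughout the
supercritical phase. The result also covers i.i.d.\ elliptic conductances. The
proof relies on the Green function asymptotics of Dario and Gu (2021) and does
not require knowledge of the mean.
\end{abstract}

\section{Introduction}

Fix $\alpha\in(0,1]$, and give the edges of the torus $(\Z/n\Z)^2$ i.i.d.\
conductances $\omega_e\in\{0\}\cup[\alpha,1]$. Call an edge open if
$\omega_e>0$, and assume that this has probability $p\in(1/2,1]$. Bernoulli
percolation is the case $\alpha=1$. Let $\cC$ be the largest open cluster, with
ties broken by a fixed rule, and put $\pi(y)=\sum_z\omega_{yz}$. The random
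walk $(X_s)$ on $\cC$ steps from $y$ to $z$ with probability
$\omega_{yz}/\pi(y)$. Its starting point is arbitrary and may depend on
$\omega$. Our object is the cover time
\[
\tau_n=\min\big\{s:\{X_0,\dots,X_s\}=\cC\big\}.
\]
We write $P^\omega,E^\omega,\var^\omega$ when $\omega$ is held fixed, and
$\PP,\EE,\var$ when it is averaged as well.

\begin{theorem}\label{thm-main}
There are $c,C,n_0>0$, depending only on the law of $\omega_e$, such that for
$n\ge n_0$ and $0\le\lambda\le\log n$,
\begin{align*}
c\e^{-C\lambda}\le\;&\PP(\tau_n\ge\EE\tau_n+\lambda n^2\log n)\le C\e^{-c\lambda},\\
&\PP(\tau_n\le\EE\tau_n-\lambda n^2\log n)\le C\e^{-c\lambda}.
\end{align*}
\end{theorem}

Larger deviations contribute little to the variance, so we also obtain its
order. Here and below, $c$ and $C$ are positive constants that may depend on
the law of $\omega_e$ and may change at each occurrence, while numbered
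constants stay fixed. We write $f\asymp g$ for $cg\le f\le Cg$, and $n$ is
always taken large.

\begin{cor}\label{cor-var}
We have $\var\tau_n\asymp n^4(\log n)^2$ and
$\EE\var^\omega\tau_n\asymp n^4(\log n)^2$. Moreover,
$\var^\omega\tau_n\ge cn^4(\log n)^2$ with probability at least $1-n^{-20}$.
\end{cor}

The mean $\EE\tau_n$ is of order $n^2(\log n)^2$. Hence $\sqrt{\tau_n}/n$,
centered at its median, is tight, and none of its limit points is degenerate.
For simple random walk on the full torus this was conjectured by Bramson and
Zeitouni \cite[Conjecture 5.1]{BZ09}. For percolation clusters, Abe
\cite{Abe15} found the order of the cover time in a box, and the general
concentration inequality of Zhai \cite{Zhai18} bounds the fluctuations under
$P^\omega$ by $O(n^2(\log n)^{3/2})$. To our knowledge, their true order was
not known for any nonconstant law of $\omega_e$.

Our main input on the environment is the following case of a theorem of Dario
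and Gu. Let $\cC_\infty$ be the infinite cluster of the same model on $\Z^2$,
and let $\Delta f(y)=\sum_z\omega_{yz}(f(z)-f(y))$.

\begin{theorem}[{\cite[Theorem 2]{DG21}}]\label{thm-DG}
There are $\kappa>0$ and random variables $\mathcal M(z)$, $z\in\Z^2$, with
$\PP(\mathcal M(z)\ge R)\le C\exp(-cR^{c})$, such that for every
$z\in\cC_\infty$ some function $g_z$ on $\cC_\infty$ satisfies
$-\Delta g_z=\one_{\{z\}}$ and
\[
\big|g_z(y)+\kappa\log|y-z|\big|\le C|y-z|^{-1/2}
\qquad\text{whenever }|y-z|\ge\mathcal M(z).
\]
\end{theorem}

Without disorder, the problem has a long history. Dembo, Peres, Rosen and
Zeitouni \cite{DPRZ04} found the leading term of the cover time of the torus.
The error was reduced by Ding \cite{Ding12}, and the second term was identified
by Belius and Kistler \cite{BK17} for Brownian motion and by Abe \cite{Abe21}
for the walk. Belius, Rosen and Zeitouni \cite{BRZ20} proved tightness on the
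sphere. Recent preprints establish limit laws: Louidor and Saglietti
\cite{LS26} for wired planar domains, Dembo, Rosen and Zeitouni \cite{DRZ26}
for Brownian motion on the torus, and Zhou \cite{Zhou26} for the discrete
torus.

These proofs use an explicit centering, which rests on the fact that the
resistance from a point to a distant set is nearly the same for all points. For
$p<1$ this fails at leading order, since the cluster has dangling paths of
length $c\log n$ (see \cite{Abe15}). The same difficulty arises for the maximum
of the Gaussian free field on the cluster, where the theorem of Schweiger and
Zeitouni \cite{SZ24} requires $p$ close to $1$. We center at a quantile and
never compute it, so we need not know which vertices are covered last. In
return, we obtain neither an expansion of $\EE\tau_n$ nor a limit law. On
regular trees, tightness without an explicit centering was proved in
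\cite{BZ09} by means of an exact recursion, which is not available here.

\medskip

We end with some notation. Let $D(x,R)$ be the set of vertices within Euclidean
distance $R$ of $x$. For a set $U$, let $\partial U$ be its outer vertex
boundary, $\bar U=U\cup\partial U$, and $\pi(U)=\sum_{y\in U\cap\cC}\pi(y)$.
For $y,z\in\cC$, the Green function $G_U(y,z)$ is $1/\pi(z)$ times the expected
number of visits to $z$ before leaving $U$, for the walk started at $y$. It is
symmetric. Throughout, $N=\log n$.

\section{Proofs}

We first describe the argument and set up its tools. We then bound the two
tails from above for a single square, transfer these bounds to the torus, and
finish with the lower bound.

\subsection{Plan of the proof}

We divide a macroscopic square into a hierarchy of smaller squares. As in
\cite{DPRZ04}, the time spent in a square $S$ is measured by a normalized
excursion count $\ell_S$. Up to a small error, $S$ is covered once $\ell_S$
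exceeds a threshold $Y_S$, and separated squares of equal size have i.i.d.\
thresholds. All the local irregularity of the cluster is contained in the
unknown law of $Y_S$.

Suppose that a large square is very likely to be covered at time $t$. Some of
its small subsquares have unusually low counts at that time, and these must be
covered too. This gives an upper bound on the tail of their thresholds
(Lemma~\ref{lem-pack}). At a later time $t+\lambda\sqrt t$, we follow the
squares containing an unvisited vertex until their deficit first reaches a
barrier. The extra time makes this less likely by a factor $\e^{-c\lambda}$,
and the tail bound cancels the remaining terms of the first moment. A slight
convexity of the barrier makes the errors summable over all scales.

Bounding the tail in a small box by placing many copies of it in a larger box
is a technique used by Ding \cite{Ding13} for the Gaussian free field.
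Lemma~\ref{lem-pack} is a tilted form of it, and our left tail bound also uses
many decoupled boxes as in that paper. First moment bounds with a curved
barrier go back to Bramson \cite{Bramson78}.

\subsection{Good environments}

\begin{lemma}\label{lem-good}
There are $A,\theta>0$ such that, with $\rho=N^A$, the following hold with
probability at least $1-n^{-20}$.
\begin{itemize}
\item[(a)] The cluster $\cC$ meets every disc of radius $\rho$, and all other
clusters have diameter less than $\rho$. If $U$ is a disc or the whole torus,
then $|\pi(U)-\theta|U||\le n^{3/2}$.
\item[(b)] For every $z\in\cC$ there is a function $g_z$ with
$-\Delta g_z=\one_{\{z\}}$ in $\cC\cap D(z,n/4)$, which satisfies the estimate
of Theorem~\ref{thm-DG} there for $|y-z|\ge\rho$.
\item[(c)] For every $z\in\cC$ we have $G_{D(z,n/5)}(z,z)\le CN$.
\end{itemize}
\end{lemma}

\begin{proof}
Copy each disc $D(z,n/3)$ into $\Z^2$ and complete the environment
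independently. Let $\rho'$ be a large multiple of $N$. Outside an event of
probability $n^{-21}$, the following standard facts hold in all these discs.
\begin{itemize}
\item[(i)] Every vertex joined to distance $\rho'$ is in $\cC_\infty$, and
every disc of radius $\rho'$ meets $\cC_\infty$
\cite[Chapters 8 and 11]{Grimmett99}.
\item[(ii)] Two vertices of $\cC_\infty$ at distance between $\rho'$ and
$10\rho'$ are joined by an open path of length at most $C\rho'$
\cite[Theorem 1.1]{AP96}.
\item[(iii)] Every self-avoiding dual path of length $k\ge\rho'$ crosses at
least $ck$ open edges \cite[Proposition 5.8]{Kesten86}.
\end{itemize}
By (i) and (ii), the vertices of the torus that are joined to distance $\rho'$
form one cluster, which is $\cC$. The sum of $\pi(y)$ over such vertices of $U$
changes by $O(N^2)$ when one conductance is changed. The bounded differences
inequality now gives (a), with $\theta=\EE[\pi(0);0\in\cC_\infty]$. Part (b)
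follows from Theorem~\ref{thm-DG} and a union bound if $A$ is large.

Part (c) is a version of the resistance bound of \cite{Abe15}. To obtain it
with the stated probability we use the level set argument of \cite{BK05}. The
function $h=G_{D(z,n/5)}(z,\cdot)$ is the voltage of a unit current, so it
changes by at most $1/\alpha$ along an open edge. For $0<s\le h(z)-C\rho'$, the
set $V_s=\{h\ge s\}$ is connected, and by (i) and (ii) its diameter is at least
$\rho'$. Applying (iii) to the dual circuit along its outer boundary, we find
$k\ge c|V_s|^{1/2}$ open edges leaving $V_s$. They carry outward currents of
total at most $1$, so half of them have voltage drop at most $2/(\alpha k)$.
Thus lowering $s$ by $C|V_s|^{-1/2}$ increases $|V_s|^{1/2}$ by at least $c$,
unless it makes $s$ nonpositive. Since $|V_s|\le n^2$, we get
$h(z)\le C\rho'+C\sum_{i\le Cn}1/i\le CN$.
\end{proof}

Call $\omega$ \emph{good} if (a)--(c) hold. All estimates under $P^\omega$
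below are uniform over good $\omega$, and the vertices in them belong to $\cC$.

Let $U=D(x,R)$ with $100\rho\le R\le n/10$. Then $G_U(y,z)$ equals $g_z(y)$
minus the mean of $g_z$ at the exit point of the walk from $y$. Consequently
\begin{equation}\label{eq-green}
\Big|G_U(y,z)-\kappa\log\frac{R}{|y-z|}\Big|\le\kappa
\qquad\text{for }y\in U,\ z\in D(x,R/2),\ |y-z|\ge\rho.
\end{equation}
Combining this with $G_U(y,z)\le G_U(z,z)\le CN$, we get
\begin{equation}\label{eq-time}
\max_y\sum_{z\in D(x,R/2)}G_U(y,z)\pi(z)\le Cn^2,
\end{equation}
and also $G_U(z,z)\asymp N$ for $z\in D(x,R/2)$ when $R\ge n^{1/3}$.

A nonnegative harmonic function in $U$ agrees on $D(x,R/10)$ with the Green
potential of a nonnegative measure on the inner boundary of that disc
(balayage). By \eqref{eq-green}, its values on $D(x,R/20)$ are therefore within
a constant factor of each other. Iterating this Harnack inequality gives, for
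any harmonic $h$ in $U$,
\begin{equation}\label{eq-holder}
|h(y)-h(x)|\le C\Big(\frac{|y-x|+\rho}{R}\Big)^{c}\max_{\bar U}|h|,
\qquad y\in U.
\end{equation}

\subsection{Cells and crossings}

Put $Q=200$, define $m$ by $Q^m\le n/1000<Q^{m+1}$, and let $r_k=Q^{m-k}$. Let
$m'$ be the largest index with $r_{m'}\ge\rho^2$. For $0\le k\le m'$, a
\emph{cell} of level $k$ is a square $S=x_S+\{0,\dots,r_S-1\}^2$ with
$r_S=r_k$. We attach to it the discs
\[
B_S=D(x_S,2r_S),\qquad U_S=D(x_S,100r_S),
\]
and the circle $\Sigma_S=\partial D(x_S,4r_S)$. A cell $S'$ is \emph{nested} in
$S$ if $\bar U_{S'}\subset B_S$. For $1\le j\le m'-k$, the cell $S$ splits into
$Q^{2j}$ cells of level $k+j$, its descendants of generation $j$. All of them
are nested in $S$.

A \emph{crossing} of $S$ is an open path that meets $B_S$, has its two
endpoints outside $U_S$, and has all its other vertices in $U_S$. We give the
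crossing $\gamma=(\gamma_0,\dots,\gamma_l)$ the weight
\[
\nu_S(\gamma)=\prod_{i=1}^{l}\omega_{\gamma_{i-1}\gamma_i}
\Big/\prod_{i=1}^{l-1}\pi(\gamma_i),
\]
which is invariant under reversal. The \emph{Poisson model} of $S$ is the
Poisson process of crossings with intensity $dt\otimes\nu_S$. Let $Y_S$ be the
first time $t$ by which it has visited every vertex of $S$ that lies on some
crossing. For good $\omega$, these vertices are those of $S\cap\cC$. The law of
$Y_S$ under $P^\omega$ depends only on the edges touching $U_S$. Its law under
$\PP$ depends only on the level $k$, and $Y_k$ denotes a variable with that
law.

The Poisson model is generated by the \emph{wired walk} of $S$. This is the
walk on the network in which $\cC\setminus U_S$ is collapsed to one vertex,
with $t$ the sum of independent exponential holding times at that vertex. A
\emph{driving walk} for $S$ is either the walk on $\cC$ or the wired walk of a
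cell in which $S$ is nested. For a driving walk, set
\[
\ell_S=q_S^{-1}\times(\text{number of crossings of $S$ completed so far}),
\]
where $q_S$ is the total mass of $\nu_S$. The long-run frequency of any path is
proportional to its weight. Hence the successive crossings
$\gamma^1,\gamma^2,\dots$ form a Markov chain with stationary law
$\bar\nu_S=\nu_S/q_S$. For the same reason, the number of visits to $z\in B_S$
has $\nu_S$-integral $\pi(z)$, and
\begin{equation}\label{eq-mean}
\nu_S(\ell_{S'})=1\qquad\text{if $S'$ is nested in $S$.}
\end{equation}
Here $\ell_{S'}$ stands for its increase along one crossing of $S$.

It follows that the crossings which visit $z$ have mass $1/G_{U_S}(z,z)$. With
$G=\max_{z\in S}G_{U_S}(z,z)\le CN$, we therefore have
\begin{equation}\label{eq-crude}
\e^{-t/G}\le P^\omega(Y_S>t)\le|S|\,\e^{-t/G},\qquad t\ge0.
\end{equation}
We fix $T=C_0N^2$, with $C_0\ge100$ so large that $P^\omega(Y_S>T/4)\le1/n$ for
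all cells.

For $z\in B_S$, let $q(z,w)$ be $\pi(z)$ times the probability that the walk
from $z$ leaves $U_S$ at $w$ without returning to $B_S$. Put
$q(z)=\sum_wq(z,w)$. By reversal, $q_S=\sum_zq(z)$. By the last exit
decomposition, $\sum_zG_{U_S}(y,z)q(z)$ is the probability of hitting $B_S$
from $y$ before leaving $U_S$. For $y\in\Sigma_S$ this probability is bounded
away from $0$ and $1$, by optional stopping for $g_z$ with $|z-x_S|\le\rho$. So
\eqref{eq-green} gives $q_S\asymp1$.

Suppose that $S'$ is nested in $S$ and that the walk is at $y\in U_S$. Given
the past, the expected further increase of $\ell_{S'}$ before the walk leaves
$U_S$ is
\begin{equation}\label{eq-potential}
\kappa\log\frac{r_S}{|y-x_{S'}|\vee r_{S'}}+O(1).
\end{equation}
Indeed, let $q$ refer to $S'$. The sum of $q/\pi$ along a crossing of $S'$ has
mean $1$ given the point at which it first hits $B_{S'}$. So for
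$y\notin U_{S'}$ the expected increase is $\sum_zG_{U_S}(y,z)q(z)/q_{S'}$, and
\eqref{eq-green} applies. For $y\in U_{S'}$, use the Markov property at the
exit from $U_{S'}$.

Finally, let $H$ be the exit distribution from $U_S$ for the walk started at a
fixed vertex of $B_S$. By the Harnack inequality, the exit distribution from
any vertex of $D(x_S,5r_S)$ lies between $cH$ and $CH$.

\begin{lemma}\label{lem-bern}
Let $f$ be a function on crossings of $S$. Suppose that $f(\gamma^i)$ has
uniformly exponential tails, given the driving walk up to the end of
$\gamma^{i-1}$. Then for $L\ge1$,
\[
P^\omega\Big(\max_{k\le2q_ST}\Big|\sum_{i\le k}f(\gamma^i)-k\bar\nu_S(f)\Big|
>C(N\sqrt L+L)\Big)\le2\e^{-L}.
\]
If $f$ is bounded and depends only on the endpoints, we may replace
$f(\gamma^i)$ by $\zeta_if(\gamma^i)$, where the $\zeta_i$ are i.i.d.\ standard
exponentials independent of the endpoints.
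\end{lemma}

\begin{proof}
The final points $w_i$ of the $\gamma^i$ form a Markov chain whose kernel is at
least $cH$. Hence
$u(w)=\sum_{i\ge1}(E^\omega_wf(\gamma^i)-\bar\nu_S(f))$ is bounded. Adding
$u(w_k)$ to the centered sum produces a martingale whose increments have
uniformly exponential conditional tails. Now apply the maximal form of
Bernstein's inequality.
\end{proof}

Let $S'$ be nested in $S$, with $r_{S'}=r_S/Q$. By \eqref{eq-potential} and the
Markov property, the lemma applies to $f=\ell_{S'}$. Using \eqref{eq-mean} and
the monotonicity of the counts, we get for $1\le L\le N^2$
\begin{equation}\label{eq-child}
P^\omega\big(|\ell_S\wedge T-\ell_{S'}\wedge T|>CN\sqrt L
\text{ at some time}\big)\le C\e^{-L}.
\end{equation}
If the walk starts in $U_S$, the contribution before its first exit also has an
exponential tail, so \eqref{eq-child} still holds.

The next lemma separates the covering of a cell from the motion outside it. It
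uses the soft local times of Popov and Teixeira \cite{PT15}, applied to cover
times in \cite{CGPV13}. We condition on both endpoints as in Alves and Popov
\cite{AP18}.

\begin{lemma}\label{lem-dec}
Let $\cS$ be a family of cells with disjoint sets $\bar U_S$, and consider a
common driving walk started outside every $U_S$. Let $\cF$ be generated by its
trajectory and holding times, with the interior of every crossing of these
cells erased. Let $\ell_S^*$ be the value of $\ell_S$ when $S\cap\cC$ becomes
covered. Then under $P^\omega$ one can construct copies of the variables $Y_S$,
$S\in\cS$, independent of each other and of $\cF$, such that for
$1\le L\le N^2$,
\[
P^\omega\big(|\ell^*_S\wedge T-Y_S\wedge T|>CN\sqrt L\big)\le C\e^{-L}.
\]
\end{lemma}

\begin{proof}
Given $\cF$, the crossings are independent, and each has law $\bar\nu_S$
conditioned on its endpoints $(w',w)$. Write $\bar\nu_S(w',w)$ for the law of
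the endpoints. The law of $w$ given $w'$ is at least $cH$, and the two
marginals agree by reversal. Hence
\[
\bar\nu_S(w',w)\ge cH(w')H(w).
\]
The \emph{core} of a crossing is its part between the first and last visits to
$B_S$. Compare the law of the core given $(w',w)$ with its law under
$\bar\nu_S$. At a core running from $z'$ to $z$, the density is
\[
\phi_{z',z}(w',w)=\frac{q(z',w')}{q(z')}\,\frac{q(z,w)}{q(z)}\,
\frac1{\bar\nu_S(w',w)}.
\]

For each $S$, take a Poisson process $\Pi_S$ of pairs (core, height), whose
intensity is the $\bar\nu_S$-law of the core times Lebesgue measure on
$(0,\infty)$. Take these independent of each other and of $\cF$. The soft local
time construction \cite[Section 4]{PT15} generates the cores, with the correct
conditional laws, so that the first $k$ of them are exactly the points of
$\Pi_S$ on or below the graph of
\[
\Phi_k(z',z)=\sum_{i\le k}\zeta_i\,\phi_{z',z}(w_i',w_i).
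\]
The $\zeta_i$ are i.i.d.\ standard exponentials independent of $\cF$. Dividing
heights by $q_S$ turns $\Pi_S$ into the cores of the Poisson model of $S$, and
we let $Y_S$ be its cover time. It remains to show that, outside an event of
probability $C\e^{-L}$,
\begin{equation}\label{eq-slt}
\max_{k\le2q_ST}\max_{z',z}|\Phi_k(z',z)-k|\le CN\sqrt L.
\end{equation}

For $y\in\Sigma_S$, let $K_y$ be the exit distribution from $U_S$ of the walk
from $y$ conditioned to avoid $B_S$. Then $q(z,\cdot)/q(z)$ is a convex
combination of the $K_y$. So $\phi_{z',z}$ is a convex combination of the
functions
\[
\psi_{y',y}(w',w)=K_{y'}(w')K_y(w)/\bar\nu_S(w',w),
\]
each of which has $\bar\nu_S$-mean $1$. The probability of exiting at $w$ while
avoiding $B_S$ is harmonic in $D(y,r_S/2)$ as a function of the starting point,
and is at most $CH(w)$ there. Its sum over $w$ is at least $c$ on $\Sigma_S$.
By \eqref{eq-holder}, for $y,\tilde y\in\Sigma_S$,
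\[
K_y\le CH,\qquad
|K_y-K_{\tilde y}|\le C\big((|y-\tilde y|+\rho)/r_S\big)^cH.
\]
Thus the functions $\psi$ are uniformly bounded. Their class has at most
$Cr_S^2$ members, and $\rho/r_S\le r_S^{-1/2}$. It therefore has, for every
$l\ge0$, a $2^{-l}$-net in the supremum norm with at most $C2^{Cl}$ elements.

Chain along these nets, and apply Lemma~\ref{lem-bern} with parameter $L+Cl$ to
$2^l$ times each increment at step $l$. The failure probabilities sum to at
most $C\e^{-L}$, and the total error is at most
$C\sum_l2^{-l}(N\sqrt{L+Cl}+L+Cl)\le CN\sqrt L$. This proves \eqref{eq-slt}.
\end{proof}

\subsection{Upper bound for the right tail}

In this subsection and the next we work in the Poisson model of a cell $S_0$ of
level at most $m/2+1$, and we write $\nu=\nu_{S_0}$. We first check that the
relevant times are of order $N^2$.

\begin{lemma}\label{lem-apriori}
There is $c_1\in(0,1)$ such that $P^\omega(Y_{S_0}>2c_1N^2)\ge2c_1$.
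\end{lemma}

\begin{proof}
Let $r=r_{S_0}\ge n^{1/3}$ and $G=G_{U_{S_0}}$. Form $Z\subset S_0\cap\cC$ by
choosing a vertex within distance $\rho$ of each point of a grid of mesh
$\lfloor\sqrt r\rfloor$ in the middle half of $S_0$. Let $h(z,z')$ be the
$\nu$-mass of the crossings that visit both $z$ and $z'$. Then $h(z,z)\le C/N$,
and for $z\ne z'$,
\[
h(z,z')\le\frac{2G(z,z')}{G(z,z)G(z',z')}
\le\frac C{N^2}\log\frac{Cr}{|z-z'|}.
\]
Let $A_z$ be the event that $z$ is unvisited at time $t=\varepsilon N^2$, and
put $W=\sum_{z\in Z}\one_{A_z}/P^\omega(A_z)$. Then $E^\omega W=|Z|$, and
$E^\omega W^2=\sum_{z,z'}\e^{th(z,z')}\le C|Z|^2$ if $\varepsilon$ is small.
Hence $P^\omega(W>0)\ge c$.
\end{proof}

Let $\delta>0$ be a small constant, to be fixed in the proof of
Proposition~\ref{prop-right}. Until that point no other constant depends on
$\delta$. Put
\[
v=2\kappa\log Q,\qquad\eta_j=\sqrt j+\delta^2j^2/N,
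\]
and note that every generation satisfies $j\le m\le N$. Given
$t\in[c_1N^2,T/4]$ and $\lambda\in[0,N]$, set $t'=t+\lambda\sqrt t\le T/3$. The
\emph{deficit} of a descendant $S$ is
\[
\xi_S=\big(t'-\ell_S(t')\big)/\sqrt t,
\]
where $\ell_S(t')$ is the count at Poisson time $t'$.

\begin{lemma}\label{lem-laplace}
Let $S\subset S'$ be descendants of generations $j\ge i\ge1$. For
$|\beta|,|\beta'|\le4\delta$,
\begin{equation}\label{eq-laplace}
\log E^\omega\e^{\beta\xi_S+\beta'\xi_{S'}}
=\tfrac v2\big(\beta^2j+2\beta\beta'i+\beta'^2i\big)
+O(\delta\eta_j+\delta^2\lambda).
\end{equation}
Now take $\lambda=0$ and $0\le\beta\le4\delta$, and put
$Z_S=\e^{\beta\xi_S}/E^\omega\e^{\beta\xi_S}$. There is $C_1$ such that
\begin{equation}\label{eq-window}
E^\omega\big[Z_S;\,|\xi_S-\beta vj|\le C_1\eta_j\big]\ge1/2.
\end{equation}
If $\tilde S$ also has generation $j$ and $|x_S-x_{\tilde S}|\ge300r_S$, then
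\begin{equation}\label{eq-pair}
E^\omega Z_SZ_{\tilde S}\le
\big(Cr_{S_0}/|x_S-x_{\tilde S}|\big)^{C\delta^2}.
\end{equation}
\end{lemma}

\begin{proof}
For two nondecreasing counts $F,F'$ along a crossing of $S_0$,
\[
F_\infty F'_\infty=\sum_s(F_s-F_{s-1})(F'_\infty-F'_s)
+\sum_s(F'_s-F'_{s-1})(F_\infty-F_{s-1}).
\]
The count $\ell_S$ has bounded jumps, which occur only when the walk is on
$\partial U_S$. Conditioning at each jump and using \eqref{eq-mean} and
\eqref{eq-potential}, we get
\[
\nu(\ell_S\ell_{S'})=vi+O(1),\qquad
\nu(\ell_S\ell_{\tilde S})\le
2\kappa\log\frac{r_{S_0}}{|x_S-x_{\tilde S}|}+C.
\]
Likewise
$F_\infty^l\le l\sum_s(F_s-F_{s-1})(F_\infty-F_{s-1})^{l-1}$, and induction
gives $\nu(\ell_S^l)\le l!\,(Cj)^{l-1}$.

Put $f=(\beta\ell_S+\beta'\ell_{S'})/\sqrt t$. The left side of
\eqref{eq-laplace} equals $t'\nu(\e^{-f}-1+f)$. The quadratic term of the
exponential series gives the main term, with error $O(\delta^2(1+\lambda))$.
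Since $j\le C\sqrt t$ and $\delta$ is small, the higher terms contribute at
most
\[
Ct\sum_{l\ge3}(C\delta/\sqrt t)^lj^{l-1}\le C\delta^3j^2/N.
\]
This proves \eqref{eq-laplace}.

Next let $f=\beta\ell_S/\sqrt t$ and
$\tilde f=\beta\ell_{\tilde S}/\sqrt t$. Under the law tilted by $Z_S$, the
deficit has mean $\sqrt t\,\nu(\ell_S(1-\e^{-f}))=\beta vj+O(\eta_j)$ and
variance $\nu(\ell_S^2\e^{-f})\le Cj$. Chebyshev's inequality gives
\eqref{eq-window}. Finally,
\[
\log E^\omega Z_SZ_{\tilde S}
=t\,\nu\big((1-\e^{-f})(1-\e^{-\tilde f})\big)
\le\beta^2\nu(\ell_S\ell_{\tilde S}),
\]
which gives \eqref{eq-pair}.
\end{proof}

We can now pass from one quantile of a large cell to the far tail of every
smaller cell.

\begin{lemma}\label{lem-pack}
There are $c_0\in(0,c_1)$ and $C_2$ with the following property. Suppose that
$k\le m/2+1$, $t\in[c_1N^2,T/4]$ and $\PP(Y_k>t)\le c_0$. Then for
$1\le j\le m'-k$ and $0\le\beta\le4\delta$,
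\[
\PP\big(Y_{k+j}>t-\sqrt t\,(\beta vj-C_2\eta_j)\big)
\le CQ^{-2j}\exp\big(\tfrac12\beta^2vj+C\delta\eta_j\big).
\]
\end{lemma}

\begin{proof}
Let $S_0$ have level $k$, and take $\lambda=0$. Let $\cS$ consist of the
descendants of generation $j$ with corners in $x_{S_0}+300r_{k+j}\Z^2$. Their
number is $M\asymp Q^{2j}$, and Lemma~\ref{lem-dec} applies to them. Write
$y=t-\sqrt t(\beta vj-C_2\eta_j)$ and $u=\PP(Y_{k+j}>y)$. For small $\delta$ we
have $0\le y\le T$. Define
\[
W=\one\{\omega\text{ is good}\}\sum_{S\in\cS}
\one\{Y_S>y\}\,\one\{|\xi_S-\beta vj|\le C_1\eta_j\}\,Z_S.
\]
By \eqref{eq-laplace}, each summand is at most
$K=\exp(\frac12\beta^2vj+C\delta\eta_j)$. It suffices to prove $Mu<K$, so
suppose that $Mu\ge K$. In particular $u\ge n^{-2}$.

The deficits are $\cF$-measurable, so under $P^\omega$ they are independent of
the $Y_S$. By \eqref{eq-window},
\[
\EE W\ge\tfrac12M(u-n^{-20})\ge Mu/4.
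\]
The variables $P^\omega(Y_S>y)$ depend on disjoint sets of edges, so they are
independent, each with mean $u$. Since \eqref{eq-pair} is uniform over good
$\omega$,
\[
\EE W^2\le MuK+u^2\sum_{S\ne\tilde S}
\Big(\frac{Cr_{S_0}}{|x_S-x_{\tilde S}|}\Big)^{C\delta^2}\le C(Mu)^2.
\]
Therefore $\PP(W>0)\ge c_2$, where $c_2>0$ does not depend on $C_2$.

If $W>0$, some $S\in\cS$ satisfies
$Y_S\wedge T\ge y\ge\ell_S(t)+(C_2-C_1)\sqrt{tj}$. Apply Lemma~\ref{lem-dec}
with $L$ a large multiple of $j$, so that its exceptional events have total
probability at most $c_2/2$. Outside these events we get
$\ell_S^*>\ell_S(t)$, provided $C_2$ is large. Then $S_0$ is not covered at
time $t$. Thus $\PP(Y_k>t)\ge c_2/2$, which is a contradiction if
$c_0<c_2/2$.
\end{proof}

Our centering constants are the quantiles
\[
t_k=\min\{t:\PP(Y_k>t)\le c_0\},\qquad0\le k\le m/2+1.
\]
They satisfy $\PP(Y_k\ge t_k)\ge c_0$. By Lemma~\ref{lem-apriori} and the
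choice of $T$, we have $2c_1N^2\le t_k\le T/4$.

\begin{prop}\label{prop-right}
For $0\le k\le m/2$ and $0\le\lambda\le N$,
\[
\PP\big(Y_k>t_{k+1}+\lambda\sqrt{t_{k+1}}\big)\le C\e^{-c\lambda}.
\]
\end{prop}

\begin{proof}
Let $S_0$ have level $k$, and put $t=t_{k+1}$ and $J=m'-k\asymp N$. Apply
Lemma~\ref{lem-pack} at level $k+1$, with generation $j-1$. Since
$\eta_j\ge1$, the shift of index only changes the constants, and we obtain
\begin{equation}\label{eq-pack}
\PP\big(Y_{k+j}>t-\sqrt t\,(\beta vj-C_3\eta_j)\big)
\le CQ^{-2j}\exp\big(\tfrac12\beta^2vj+C\delta\eta_j\big)
\end{equation}
for $2\le j\le J$ and $0\le\beta\le4\delta$. Define increasing slopes and a
barrier by
\[
\beta_j=\delta\big(2-j^{-1/8}+(j/N)^{1/2}\big)\in[\delta,3\delta],\qquad
b_j=\beta_jvj+\lambda/2-C_4\eta_j.
\]
We will take $C_4$ large and then $\delta$ small. In particular
$t'-\sqrt t\,b_j\le T$ for all $j$.

For each descendant $S$, construct $Y_S$ by applying Lemma~\ref{lem-dec} to the
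family $\{S\}$. Carry out these constructions independently given the walk.
Under $P^\omega$, each $Y_S$ is then independent of the vector of deficits of
$S$ and its ancestors. In generation $j$, use Lemma~\ref{lem-dec} and
\eqref{eq-child} with $L=(2\log Q+1)j+\lambda$. Outside an event of probability
$C\e^{-\lambda}$, the environment is good and every $S$ of generation $j\ge2$
that is uncovered at time $t'$ satisfies
\begin{equation}\label{eq-uncovered}
Y_S>\big(\ell_S(t')\vee\ell_{S^-}(t')\big)\wedge T-C\sqrt{t(j+\lambda)},
\end{equation}
where $S^-$ is the parent of $S$. We discard this exceptional event.

If $Y_{S_0}>t'$, some unvisited vertex lies in a chain of descendants
$S_1\supset\dots\supset S_J$. We distinguish cases according to the first $j$
with $\xi_{S_j}\ge b_j$.

\medskip\noindent\emph{Case 1: $j=1$.}
By \eqref{eq-laplace} with $\beta=\delta$, the probability that some cell of
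generation $1$ has deficit at least $b_1$ is at most $C\e^{-\delta\lambda/4}$.

\medskip\noindent\emph{Case 2: $2\le j\le J$.}
Here $\xi_{S_{j-1}}<b_{j-1}$. We have $\eta_j\le4\eta_{j-1}$, and
$C\sqrt\lambda-\lambda/4$ is bounded above. So for large $C_4$,
\[
b_{j-1}-\lambda+C\sqrt{j+\lambda}\le\beta_jvj-C_3\eta_j.
\]
Put $i=\lfloor j/2\rfloor$. By \eqref{eq-uncovered}, the cell $S_j$ satisfies
\begin{equation}\label{eq-three}
\xi_{S_j}\ge b_j,\qquad\xi_{S_i}<b_i,\qquad
Y_{S_j}>t-\sqrt t\,(\beta_jvj-C_3\eta_j).
\end{equation}
We bound the probability of \eqref{eq-three} for a fixed cell. Let
$\sigma=\beta_j-\beta_i$. The first two conditions imply
\[
\Big(\beta_j+\frac{\sigma i}j\Big)\xi_{S_j}-\sigma\xi_{S_i}
\ge\beta_j^2vj+\sigma^2vi+\frac{\delta\lambda}2-C\delta\eta_j.
\]
By \eqref{eq-laplace}, the logarithm of the exponential moment of the left side
is
\[
\tfrac v2\big(\beta_j^2j+\sigma^2i(1-i/j)\big)
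+O(\delta\eta_j+\delta^2\lambda).
\]
Hence, uniformly over good $\omega$, the first two conditions hold with
probability at most
\[
\exp\big(-\tfrac12\beta_j^2vj-\tfrac12\sigma^2vi
-\tfrac14\delta\lambda+C\delta\eta_j\big).
\]
The third condition is independent of them under $P^\omega$, and its averaged
probability is bounded by \eqref{eq-pack}. Summing over the $Q^{2j}$ cells, we
find that generation $j$ contributes at most
\[
C\exp\big(-\tfrac14\delta\lambda-\tfrac12\sigma^2vi+C\delta\eta_j\big).
\]
Now $\sigma\ge c\delta(j^{-1/8}+(j/N)^{1/2})$ and $i\ge j/3$. For small
$\delta$ it follows that
\begin{align*}
\tfrac12\sigma^2vi-C\delta\eta_j
&\ge c\delta^2\big(j^{3/4}+j^2/N\big)-C\delta\sqrt j-C\delta^3j^2/N\\
&\ge c\delta^2j^{3/4}-C\delta\sqrt j.
\end{align*}
The sum over $j$ is thus at most $C(\delta)\e^{-\delta\lambda/4}$.

\medskip\noindent\emph{Case 3: there is no such $j$.}
Then $\xi_{S_J}<b_J$. For large $C_4$, \eqref{eq-uncovered} gives
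\[
Y_{S_J}>y+\sqrt t\,(\delta vJ+\lambda/4),\qquad
\text{where }y=t-\sqrt t\,(4\delta vJ-C_3\eta_J)\ge0.
\]
A cell $S$ of generation $J$ has at most $N^C$ vertices. So \eqref{eq-crude}
shows that
\[
P^\omega(Y_S>y+y')\le N^C\e^{-y'/(CN)}P^\omega(Y_S>y),\qquad y'\ge0.
\]
Average over good $\omega$, apply \eqref{eq-pack} with $\beta=4\delta$, and sum
over the cells. The probability of this case is at most
\[
CN^C\exp\big(-c\lambda-c\delta J+C\delta^2J+C\delta\sqrt J\big).
\]
This is at most $\e^{-c\lambda}$ for small $\delta$ and large $n$, because
$J\asymp N$.

\medskip
Fixing $\delta$ and adding the three bounds completes the proof.
\end{proof}

\subsection{Upper bound for the left tail}

Taking $\lambda$ to be a large constant in Proposition~\ref{prop-right} gives
$t_k\le t_{k+1}+CN$. Hence
\begin{equation}\label{eq-quantiles}
t_k\ge t_1-CkN,\qquad1\le k\le m/2.
\end{equation}
So each of many smaller cells has a fixed chance of staying uncovered almost
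until time $t_1$.

\begin{prop}\label{prop-left}
For $0\le\lambda\le N$ we have $\PP(Y_0\le t_1-\lambda N)\le C\e^{-c\lambda}$.
\end{prop}

\begin{proof}
By adjusting the constants, we may assume that $C\le\lambda\le c_1N$. Put
$t=t_1-\lambda N\ge c_1N^2$ and $k=\lfloor\varepsilon\lambda\rfloor$, where
$\varepsilon$ is a small constant. By \eqref{eq-quantiles},
$t_k\ge t+3\lambda N/4$. In a cell $S_0$ of level $0$, take a separated family
$\cS$ of $M\asymp Q^{2k}$ descendants of generation $k$, as in the proof of
Lemma~\ref{lem-pack}, and apply Lemma~\ref{lem-dec} to it. Consider three
events:
\begin{itemize}
\item[(i)] $Y_S\ge t_k$ for some $S\in\cS$;
\item[(ii)] $|\ell^*_S\wedge T-Y_S\wedge T|\le\lambda N/4$ for all $S\in\cS$;
\item[(iii)] $\ell_S(t)\le t+\lambda N/4$ for all $S\in\cS$.
\end{itemize}
If all three occur, then $\ell_S^*>\ell_S(t)$ for some $S$, and so $Y_{S_0}>t$.

It remains to bound the probability that $\omega$ is good and one of them
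fails. For (i) it is at most $(1-c_0)^M$, since the cells use disjoint sets of
edges. For (ii) it is at most $CM\e^{-\lambda}$, by Lemma~\ref{lem-dec} with
$L=\lambda$. For (iii) it is at most $M\e^{Ck-c\lambda}$, by
\eqref{eq-laplace} at time $t'=t$ with $\beta=-\delta$. If $\varepsilon$ is
small, all three bounds are at most $C\e^{-c\lambda}$.
\end{proof}

\subsection{From cells to the torus}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm-main} and
Corollary~\ref{cor-var}]
Cover the torus by a bounded family $\cS$ of cells of level $0$, with corners
on a grid whose spacings are at most $r_0/20$. Partition the torus into sets
$A_S\subset S$. Fix a good $\omega$, take the walk on $\cC$ as the driving
walk, and let $1\le L\le N$. The following statements hold outside an event of
probability $C\e^{-L}$.

For two cells with neighboring corners, there is a cell of level $1$ nested in
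both. By \eqref{eq-child}, the numbers $\ell_S\wedge T$, $S\in\cS$, are
therefore always within $CN\sqrt L$ of each other. Next, by \eqref{eq-time} and
the Markov property, Lemma~\ref{lem-bern} applies to $n^{-2}$ times the time
that a crossing spends in $A_S$. The same tail bound holds for an initial piece
of the walk inside $U_S$. So while $\ell_S\le T$, the time spent in $A_S$ is
$\pi(A_S)\ell_S+O(n^2N\sqrt L)$. Sum over $S$, and use monotonicity once one of
the counts has reached $T$. At every step $s$ and for every $S\in\cS$, we get
\[
\big|(s/\pi(\cC))\wedge T-\ell_S\wedge T\big|\le CN\sqrt L.
\]

Let $\tau_S$ be the cover time of $S\cap\cC$, so that $\tau_n=\max_S\tau_S$. If
$X_0\notin U_S$, which holds for at least one $S$, then Lemma~\ref{lem-dec} for
the family $\{S\}$ gives
\begin{equation}\label{eq-transfer}
\big|(\tau_S/\pi(\cC))\wedge T-Y_S\wedge T\big|\le CN\sqrt L.
\end{equation}
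If $X_0\in U_S$, we apply the lemma from the first exit time of $U_S$. This
still gives the upper bound on $\tau_S$ contained in \eqref{eq-transfer}.

Recall that $t_1\le T/4$ and $\pi(\cC)=\theta n^2+O(n^{3/2})$. Take
$L=\lambda\vee1$, average over $\omega$, and use a union bound over $\cS$.
Propositions~\ref{prop-right} and~\ref{prop-left} yield
\begin{equation}\label{eq-final}
\PP\big(|\tau_n-\theta n^2t_1|\ge\lambda n^2N\big)\le C\e^{-c\lambda},
\qquad0\le\lambda\le N.
\end{equation}

To treat larger deviations, take $L=N$ in \eqref{eq-transfer} and recall that
$P^\omega(Y_S>T/4)\le1/n$. For good $\omega$ this gives
$P^\omega(\tau_n>\pi(\cC)T/2)\le1/2$ from every starting point. By the Markov
property, $E^\omega\tau_n^4\le C(n^2N^2)^4$. For arbitrary $\omega$, summing
commute times along a spanning tree bounds the expected cover time by $Cn^4$,
so $E^\omega\tau_n^4\le Cn^{16}$. Thus $\EE\tau_n^4\le C(n^2N^2)^4$.

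Deviations larger than $n^2N^2$ have probability at most $Cn^{-c}$ by
\eqref{eq-final}. We bound their contribution by the Cauchy--Schwarz inequality
and integrate \eqref{eq-final} for the rest. This gives
\[
\EE(\tau_n-\theta n^2t_1)^2\le Cn^4N^2.
\]
Hence $\EE\var^\omega\tau_n\le\var\tau_n\le Cn^4N^2$. Also
$\EE\tau_n=\theta n^2t_1+O(n^2N)\asymp n^2N^2$, so we may center at
$\EE\tau_n$ in \eqref{eq-final}.
\end{proof}

\subsection{Lower bound for the right tail}

The lower bounds come from the time needed to find one distant vertex. Put
$d=n/100$.

\begin{lemma}\label{lem-avoid}
Let $\omega$ be good, $|y-z|>d$ and $\lambda\ge0$. The walk from $y$ avoids $z$
for $\lambda n^2N$ steps with probability at least $c\e^{-C\lambda}$.
\end{lemma}

\begin{proof}
A \emph{passage} starts when the walk enters $D(z,d)$ and ends when it next
leaves $U=D(z,10d)$. A passage started at $y'$ hits $z$ with probability
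$G_U(y',z)/G_U(z,z)\le C/N$. The time it spends in $D(z,d)$ has mean at least
$cn^2$, by \eqref{eq-green} and Lemma~\ref{lem-good}(a). Its second moment is
at most $Cn^4$ by \eqref{eq-time}. So a passage lasts at least $cn^2$ steps
with probability at least $c$, even when it is conditioned to avoid $z$.

Let $k=\lceil C(1+\lambda)N\rceil$, and sample $k$ successive passages, each
conditioned in turn to avoid $z$. With probability at least $1/2$, their total
length exceeds $\lambda n^2N$. The true law of the walk is at least
$(1-C/N)^k$ times this law, which proves the lemma.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm-main} and
Corollary~\ref{cor-var}]
Fix a good $\omega$ and an integer $s\ge0$. Let $s'$ be the first time after
$s$ at which the walk leaves $D(X_s,3d)$. By \eqref{eq-time},
$P^\omega(s'>s+n^2N)\le C/N$. If $\tau_n>s'$, some vertex is unvisited at both
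times $s$ and $s'$, and it is farther than $d$ from $X_s$ or from $X_{s'}$.
Apply Lemma~\ref{lem-avoid} at the first time from $s$ onward at which some
unvisited vertex is farther than $d$ from the walk. We obtain
\begin{equation}\label{eq-lower}
P^\omega(\tau_n>s+\lambda n^2N)\ge c\e^{-C\lambda}P^\omega(\tau_n>s').
\end{equation}

First take $s=\lfloor\EE\tau_n-Cn^2N\rfloor$ with $C$ large. The variance bound
gives $\PP(\tau_n>s',\ \omega\text{ is good})\ge1/2$. Averaging
\eqref{eq-lower} proves the lower bound in Theorem~\ref{thm-main}.

Next let $\mu$ be a median of $\tau_n$ under $P^\omega$, and take
$s=\lfloor\mu-2n^2N\rfloor\vee0$. If $s=0$, then $\tau_n>s'$ surely. Otherwise
$P^\omega(\tau_n>s')\ge1/2-C/N$. In both cases \eqref{eq-lower} with
$\lambda=4$ gives $P^\omega(\tau_n\ge\mu+n^2N)\ge c$. Since
$P^\omega(\tau_n\le\mu)\ge1/2$, we conclude that
$\var^\omega\tau_n\ge cn^4N^2$ for every good $\omega$. The remaining lower
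bounds follow by averaging.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{Abe15}
Y.~Abe. Effective resistances for supercritical percolation clusters in boxes.
{\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 51, 2015.

\bibitem{Abe21}
Y.~Abe. Second-order term of cover time for planar simple random walk.
{\em J. Theoret. Probab.}, 34, 2021.

\bibitem{AP18}
C.~Alves and S.~Popov. Conditional decoupling of random interlacements.
{\em ALEA Lat. Am. J. Probab. Math. Stat.}, 15, 2018.

\bibitem{AP96}
P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli
percolation. {\em Ann. Probab.}, 24, 1996.

\bibitem{BK17}
D.~Belius and N.~Kistler. The subleading order of two dimensional cover times.
{\em Probab. Theory Related Fields}, 167, 2017.

\bibitem{BRZ20}
D.~Belius, J.~Rosen, and O.~Zeitouni. Tightness for the cover time of the two
dimensional sphere. {\em Probab. Theory Related Fields}, 176, 2020.

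\bibitem{BK05}
I.~Benjamini and G.~Kozma. A resistance bound via an isoperimetric inequality.
{\em Combinatorica}, 25, 2005.

\bibitem{Bramson78}
M.~Bramson. Maximal displacement of branching Brownian motion.
{\em Comm. Pure Appl. Math.}, 31, 1978.

\bibitem{BZ09}
M.~Bramson and O.~Zeitouni. Tightness for a family of recursion equations.
{\em Ann. Probab.}, 37, 2009.

\bibitem{CGPV13}
F.~Comets, C.~Gallesco, S.~Popov, and M.~Vachkovskaia. On large deviations for
the cover time of two-dimensional torus. {\em Electron. J. Probab.}, 18, 2013.

\bibitem{DG21}
P.~Dario and C.~Gu. Quantitative homogenization of the parabolic and elliptic
Green's functions on percolation clusters. {\em Ann. Probab.}, 49, 2021.

\bibitem{DPRZ04}
A.~Dembo, Y.~Peres, J.~Rosen, and O.~Zeitouni. Cover times for Brownian motion
and random walks in two dimensions. {\em Ann. of Math.}, 160, 2004.

\bibitem{DRZ26}
A.~Dembo, J.~Rosen, and O.~Zeitouni. Limit law for Brownian cover time of the
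two-dimensional torus. Preprint, arXiv:2610.03555.

\bibitem{Ding12}
J.~Ding. On cover times for 2D lattices. {\em Electron. J. Probab.}, 17, 2012.

\bibitem{Ding13}
J.~Ding. Exponential and double exponential tails for maximum of
two-dimensional discrete Gaussian free field.
{\em Probab. Theory Related Fields}, 157, 2013.

\bibitem{Grimmett99}
G.~Grimmett. {\em Percolation}. Second edition, Springer, 1999.

\bibitem{Kesten86}
H.~Kesten. Aspects of first passage percolation. In {\em \'Ecole d'\'et\'e de
probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180. Springer, 1986.

\bibitem{LS26}
O.~Louidor and S.~Saglietti. A limit in law for the cover time and last visited
vertex of wired planar domains. Preprint, arXiv:2602.21277.

\bibitem{PT15}
S.~Popov and A.~Teixeira. Soft local times and decoupling of random
interlacements. {\em J. Eur. Math. Soc.}, 17, 2015.

\bibitem{SZ24}
F.~Schweiger and O.~Zeitouni. The maximum of log-correlated Gaussian fields in
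random environment. {\em Comm. Pure Appl. Math.}, 77, 2024.

\bibitem{Zhai18}
A.~Zhai. Exponential concentration of cover times.
{\em Electron. J. Probab.}, 23, 2018.

\bibitem{Zhou26}
Y.~Zhou. A limit law for the cover time of the two-dimensional discrete torus.
Preprint, arXiv:2610.01852.

\end{thebibliography}
\end{document}
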